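\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,ntheorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\Proof{\noindent{\bf Proof}\quad}
\def\qed{\hfill$\Box$\smallskip}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}
\def\mca{{\mathcal A}}\def\mcc{{\mathcal C}}\def\mce{{\mathcal E}}
\def\la{\langle}\def\ra{\rangle}

\begin{document}
\title{Universality of Band Structures of Periodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dirac cones, double Dirac cones and Weyl points have been established for continuum operators one at a time. This work determines all the band degeneracies that can occur for $-\Delta+V$. Fix any space group in any dimension $d\ge2$, and any smooth finite-band Hamiltonian with that symmetry and time reversal symmetry. We prove that it is reproduced by an isolated group of bands of $-\Delta+V$, where $V$ is a real trigonometric polynomial with the same symmetry. The Bloch bundle is reproduced exactly. The Hamiltonian is reproduced within any error on the whole Brillouin zone, and exactly to any finite order at finitely many prescribed momenta. Hence symmetry is the only restriction on a degeneracy. In particular, super honeycomb symmetry admits Dirac cones of every multiplicity $4n$ at the $\Gamma$ point, and no other multiplicity is possible there. We also obtain Weyl semimetals without magnetic field, nodal lines of every knot type, and bands of every topological type. The construction extends to interfaces and defects.
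\end{abstract}

{\small{\bf MSC codes}: 35J10, 35P05, 35Q40, 81Q35}

\tableofcontents

\section{Introduction}

Much of the behaviour of waves in a crystal is decided at the points where energy bands touch. The Dirac points of graphene are the best known case. Another is the fourfold double Dirac cone, which underlies a photonic analogue of the quantum spin Hall effect \cite{WH}. Physicists have catalogued many more degeneracies, and many topological types of bands, usually by writing down a tight-binding or $k\cdot p$ matrix with the right symmetry. It is not clear which of these matrices come from a wave equation. In $H_V=-\Delta+V$ the kinetic term is fixed and only one real function is free. Tunnelling between the ground states of two wells has a fixed sign and weakens with distance, and in the plane two bonds cannot pass each other.

The rigorous theory has advanced example by example. Fefferman and Weinstein \cite{FW} proved the existence of Dirac points for honeycomb potentials; see also \cite{BC}. Cao and Zhu \cite{CZ1} obtained a double Dirac cone by imposing an extra translation symmetry, and pointed to richer symmetries and higher degeneracies as the next problem. The associated edge states were studied in \cite{CZ2,AQ}. Quadratic and threefold degeneracies were treated in \cite{KMOW,GZZ,DL,AFL}. Twofold Weyl points in a continuum model were constructed only recently, by Lyman and Weinstein \cite{LW}, with the help of a magnetic field. Their paper asks which types of degeneracy are possible. In the opposite direction, generic potentials have nondegenerate gap edges \cite{TY} and, on closed manifolds with finite symmetry, irreducible eigenspaces \cite{MS}. These results exclude features for most potentials, but do not say what can be built.

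In this paper we show that everything allowed by symmetry can be built. The main result, Theorem \ref{thm-main}, starts from an arbitrary finite-band Hamiltonian $A(k)$ with a space group symmetry and time reversal symmetry. It produces a real trigonometric polynomial $V$ for which an isolated group of bands of $H_V$ has the same equivariant Bloch bundle, and a Hamiltonian as close to $A(k)$ as we wish. No rescaling of energy or length is involved. At finitely many chosen momenta the agreement is exact to any chosen order, so even unstable degeneracies are reproduced. It follows that the degeneracies of $H_V$ are precisely the equivariant $k\cdot p$ models (Corollary \ref{cor-local}). For instance, the double Dirac cone is the first member of a family of $4n$-fold cones, each of which can be the only spectrum at its energy (Corollary \ref{cor-cones}).

The proof passes from matrices to networks of wires, and from wires to potentials. It builds on several earlier ideas. Approximating a graph by a continuous operator and then correcting the error topologically is the method by which Colin de Verdi\`ere prescribed finitely many eigenvalues \cite{CdV}. Gaps of periodic operators were prescribed in \cite{Kh}, and Wallace's model was obtained as a strong binding limit in \cite{FLW}. We remove crossings by one-particle versions of the subdivision and crossing gadgets of Oliveira and Terhal \cite{OT}. Thin networks are studied in \cite{KZ,EP,Po}, and smoothing a singular measure is a device of Zhikov \cite{Zh}. To our knowledge, no earlier result prescribes a band structure as a function of momentum for a general model. Two features of the construction make this possible. The wires carry fast waves, so they transmit hoppings of either sign and any size. They are then turned into a potential by a Gaussian convolution, which respects every symmetry and needs no analysis of the junctions.

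The paper is organized as follows. Section \ref{sec-models} defines band models. Section \ref{sec-main} states and proves the main theorem. Section \ref{sec-interface} drops periodicity and treats interfaces. Section \ref{sec-examples} derives the classification of degeneracies and gives examples.

\section{Band models and symmetries}\label{sec-models}

This section describes the structure that any isolated group of bands must have.

\subsection{Floquet--Bloch theory with a space group}

Let $d\ge2$ and let $G$ be a space group, that is, a discrete group of isometries of $\R^d$ with compact quotient. Let $\Lambda$ be its lattice of translations, $\Omega$ a unit cell, and $\Omega^*=\R^d/\Lambda^*$ the Brillouin zone. The group $\hat G=G\times\{1,\mcc\}$ acts on functions by
$$(gf)(x)=f(g^{-1}x),\qquad \mcc f=\overline f .$$
For $k\in\Omega^*$ put
$$L^2_k=\{f\in L^2_{loc}:\ f(x+l)=e^{ik\cdot l}f(x)\ \text{ for all } l\in\Lambda\},$$
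with the inner product of $L^2(\Omega)$, antilinear in the first variable. Each $g\in\hat G$ maps $L^2_k$ to $L^2_{gk}$, where an isometry acts on $k$ by its linear part and $\mcc k=-k$. A translation $l\in\Lambda$ acts on $L^2_k$ as the scalar $e^{-ik\cdot l}$. A map is called \emph{equivariant} if it commutes with $\hat G$.

If $V$ is real, bounded and $G$-invariant, the restriction $H_V(k)$ of $H_V$ to $L^2_k$ has eigenvalues $\mu_1(k)\le\mu_2(k)\le\cdots$, and these sweep out the spectrum of $H_V$ \cite{Ku}. Regularity in $k$ always refers to the identification of $L^2_k$ with $L^2_0$ through $e^{ik\cdot x}$.

\subsection{Band models}

\begin{definition}
A band model $(\mce,A)$ consists of
\begin{enumerate}
\item a smooth Hermitian vector bundle $\mce$ of finite rank over $\Omega^*$;
\item a smooth action of $\hat G$ by maps $\mce_k\to\mce_{gk}$, unitary for $g\in G$ and antiunitary for $\mcc$, in which $l\in\Lambda$ acts on $\mce_k$ as $e^{-ik\cdot l}$;
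\item a smooth equivariant family of self-adjoint operators $A(k)$ on $\mce_k$.
\end{enumerate}
\end{definition}

If $\pm L$ are not in the spectrum of $H_V$, the spectral subspaces of $H_V(k)$ for $(-L,L)$ form a band model. The main theorem is a converse to this remark.

Tight-binding Hamiltonians are also band models. For a locally finite $G$-invariant set $X\subset\R^d$, let $\ell_k(X)$ be the space of functions on $X$ with $u(x+l)=e^{ik\cdot l}u(x)$. These spaces form a bundle $\ell(X)$. By Fourier series, the band models on $\ell(X)$ are given by the real symmetric $G$-invariant matrices $(A_{xy})_{x,y\in X}$ whose entries decay faster than any power of $|x-y|$. The truncations to $|x-y|\le R$ converge in every $C^r$ norm as $R\to\infty$.

We call $X$ \emph{free} if it is a finite union of orbits on which $G$ acts freely.

\begin{lemma}\label{lem-embed}
The bundle $\mce$ of any band model embeds isometrically and equivariantly in $\ell(X)$ for some free set $X$.
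\end{lemma}

\Proof
The group $\hat G$ acts on sections, and every section is a complex combination of two $\mcc$-invariant ones. So there are smooth $\mcc$-invariant sections $s_1,\dots,s_N$ that span every fibre. Let $X$ consist of $N$ free orbits $Gx_j$. For $e\in\mce_k$ set
$$(Te)(gx_j)=\la (gs_j)(k),e\ra,\qquad g\in G.$$
Then $Te\in\ell_k(X)$, and $T$ is injective and equivariant. The required map is $T(T^*T)^{-1/2}$.
\qed

\section{Realization of band models}\label{sec-main}

We state the main theorem first. Sections \ref{sec-cross}--\ref{sec-gauss} carry out three reductions, and Section \ref{sec-proof} combines them.

\subsection{Main theorem of realization}

\begin{theorem}\label{thm-main}
Let $G$ be a space group in dimension $d\ge2$ and let $(\mce,A)$ be a band model. Let $Z\subset\Omega^*$ be finite, $r\in\N$, $\epsilon>0$ and $L>\max_k\|A(k)\|$. Then there is a real $G$-invariant trigonometric polynomial $V$ with the following properties.
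\begin{enumerate}
\item The points $\pm L$ are not in the spectrum of $H_V$. There is a smooth equivariant family of unitary maps $\Phi(k)$ from $\mce_k$ onto the spectral subspace of $H_V(k)$ for $(-L,L)$.
\item The Hamiltonian $h(k)=\Phi(k)^*H_V(k)\Phi(k)$ satisfies
\begin{equation}
\|h-A\|_{C^r(\Omega^*)}<\epsilon,\qquad h(k)-A(k)=O(|k-k_0|^{r+1})\quad\text{for each }k_0\in Z.
\end{equation}
\item The spectral subspace of $H_V$ below $-L$ has an orthonormal basis of real, exponentially decaying Wannier functions, which $G$ permutes up to sign.
\end{enumerate}
\end{theorem}

Since $L$ is arbitrary, the gaps around the prescribed bands can be as wide as we like. Conclusion 3 says that the bands below them are topologically trivial.

\begin{remark}
One cannot ask for $h=A$ everywhere, because $H_V$ has no flat bands \cite{Th}. Nor can one ask that the prescribed bands be the lowest ones, because $\mu_1(0)\le\mu_1(k)\le\mu_1(0)+|k|^2$. The potentials we construct are large. We give no bound on their size or on the number of lower bands.
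\end{remark}

In the next three subsections we fix a free set $X$ and numbers $R,M>0$. We denote by $\mca$ the set of all real symmetric matrices on $X$ with $|A_{xy}|\le M$, and $A_{xy}=0$ for $|x-y|>R$. These matrices need not be $G$-invariant.

\subsection{Removing the crossings}\label{sec-cross}

An \emph{edge} of a symmetric matrix $B$ is a pair $y\ne y'$ with $B_{yy'}\ne0$. When the indices are points of $\R^d$, we draw the edge as the segment $[y,y']$.

\begin{proposition}\label{prop-net}
There is a locally finite $G$-invariant set $Y\supset X$, and for each $A\in\mca$ a real symmetric matrix $B=B(A)$ on $Y$, such that:
\begin{enumerate}
\item the off-diagonal part of $B$ is $G$-invariant, of finite range and independent of $A$; an edge contains no point of $Y$ except its ends, and two edges meet only at a common end;
\item the diagonal entries are uniformly bounded, and depend continuously, locally and equivariantly on $A$;
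\item the block of $B$ on $Y\setminus X$ is uniformly positive definite, and the Schur complement of $B$ on $X$ is $A$.
\end{enumerate}
\end{proposition}

\Proof
We repeat a single operation. Let $B$ be a symmetric matrix on a $G$-set $Y$, and let $O$ be a new $G$-set with finitely many orbits. Take finitely supported real vectors $v_o$ on $Y$ with $v_{go}=gv_o$, and weights $a_o$ between two positive constants. \emph{Attaching} $O$ means passing to the matrix $B'$ on $Y\sqcup O$ defined by
$$\la u,B'u\ra=\la u|_Y,B\,u|_Y\ra+\sum_{o\in O}a_o\big|a_o^{-1}u(o)+\la v_o,u|_Y\ra\big|^2 .$$
Its block on $O$ is diagonal with entries $a_o^{-1}$, and
$$B'_{oy}=v_o(y),\qquad B'_{yy'}=B_{yy'}+\sum_o a_ov_o(y)v_o(y').$$
The Schur complement of $B'$ on $Y$ is $B$. Hence any matrix obtained from $A$ by finitely many attachments has property 3.

\emph{Step 1: moving $A$ to the diagonal.} Attach the set $O$ of triples $(x,y,\pm)$ with $x,y\in X$ and $0<|x-y|\le R$, taking
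$$v_o=\delta_x\pm\delta_y,\qquad a_o=M\mp A_{xy}/4 .$$
The ordered pairs $(x,y)$ and $(y,x)$ each contribute $-A_{xy}/2$ to the entry $xy$, which therefore becomes zero. Every edge now joins $X$ to $O$ and has entry $\pm1$. Only the diagonal depends on $A$. The group $G$ acts freely on vertices and edges, and we orient each edge from $X$ to $O$. All later attachments have $a_o=1$ and are independent of $A$, which gives property 2.

\emph{Step 2: drawing the edges.} Tile $\R^d$ by the translates of a Dirichlet fundamental polytope $P$. For a generic centre, the points of $X$ lie in the interiors of the tiles. Place $O$ equivariantly at further distinct interior points. We claim that the edges can be drawn equivariantly as polygonal arcs, which meet the vertices only at their ends and whose other multiple points are \emph{crossings}. A crossing is a point interior to exactly two straight pieces, with different directions.

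For one edge in each orbit, choose a chain of tiles leading from one end to the other, with consecutive tiles sharing a $(d-1)$-dimensional wall. For each passage choose a short segment, a \emph{bridge}, which cuts the wall obliquely at an interior point $z$. Outside a locally finite union of affine subspaces of codimension at least two, the stabilizer of a point is trivial or is generated by one reflection. We take every $z$ of this kind, and take the points $z$ of different bridges in different orbits. If the bridges are short enough, two of their translates meet only when they are mirror images, and then they form a crossing.

It remains to join finitely many pairs of points, which are vertices or ends of bridges, inside $P$. The half-bridges in $P$ are disjoint slits and do not disconnect its interior. So the points can be joined, off the bridges, by polygonal arcs in general position. Translating these arcs by $G$ proves the claim.

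An oriented edge $yy'$ with entry $b$ is subdivided by attaching a vertex $o$ with $v_o=\delta_y-b\delta_{y'}$. This deletes the edge and creates the edges $yo$ and $oy'$. We do this equivariantly, placing new vertices at all corners of the arcs, and at the four points of the arcs at a small fixed distance from each crossing. All edges are now straight.

\emph{Step 3: the crossings.} Each crossing $o$ lies on two short oriented edges $y_1y_1'$ and $y_2y_2'$, with entries $b_1$ and $b_2$. Attach the set of crossings with
$$v_o=\delta_{y_1}-b_1\delta_{y_1'}+\delta_{y_2}-b_2\delta_{y_2'} .$$
This family is equivariant, also at crossings on a mirror, because the formula is symmetric in the two edges. The attachment deletes both edges. It creates the four sides of the rectangle $y_1y_2y_1'y_2'$ and the four segments joining its corners to its centre $o$. These do not cross each other or any other edge. This proves property 1.
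\qed

\subsection{Hopping through fast wires}\label{sec-wires}

Let $\Sigma\subset\R^d$ be the union of $Y$ and the edges of $B$. An edge $e$ has length $\ell_e$ and entry $b_e\neq0$. For a large integer $n$ define
\begin{equation}\label{eq-p}
p_e=\frac{2\pi n-\frac\pi2\operatorname{sgn}b_e}{\ell_e},\qquad c_e=\frac{|b_e|}{p_e},\qquad m_y=\begin{cases}1,&y\in X,\\ 1/n,&y\in Y\setminus X.\end{cases}
\end{equation}
Let $\nu$ be the measure on $\Sigma$ with mass $m_y$ at $y$ and density $c_e$ along $e$. Let $U$ equal $B_{yy}/m_y$ at $y$ and $-p_e^2$ inside $e$. For continuous functions on $\Sigma$ that are $H^1$ on the edges, put
$$I(f_1,f_2)=\sum_ec_e\int_e\overline{f_1'}f_2'\,ds,\qquad Q(f_1,f_2)=I(f_1,f_2)+\int U\overline{f_1}f_2\,d\nu .$$
The closed form $Q$ defines a self-adjoint operator $H_\Sigma$ on $L^2(\nu)$. Let $\Pi:L^2(\nu)\to\ell^2(X)$ be the restriction. Let $N_e$ be the number of negative Dirichlet eigenvalues of $-\partial_s^2-p_e^2$ on $e$, and let $N_0$ be the sum of $N_e$ over the edges modulo $\Lambda$.

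\begin{proposition}\label{prop-wire}
\begin{enumerate}
\item As $n\to\infty$, $\|(H_\Sigma-i)^{-1}-\Pi^*(A-i)^{-1}\Pi\|\to0$ uniformly in $A\in\mca$.
\item Let $A$ range over a compact set of $G$-invariant matrices in $\mca$. Suppose that each $A(k)$ has $m$ eigenvalues in $(-L,L)$ and that the others exceed $L$. Then, for large $n$, $H_\Sigma(k)$ has $N_0$ eigenvalues below $-L$, $m$ eigenvalues in $(-L,L)$, and none at $\pm L$. Moreover
$$\Pi(H_\Sigma(k)-z)^{-1}\Pi^*\longrightarrow(A(k)-z)^{-1}$$
in every $C^r(\Omega^*)$, uniformly in $A$ and in $|z|=L$.
\end{enumerate}
\end{proposition}

\Proof
Let $z$ lie in a bounded set, and put $\kappa_e=(p_e^2+z)^{1/2}=p_e+O(1/n)$. By \eqref{eq-p},
\begin{equation}\label{eq-trig}
\cos\kappa_e\ell_e=O(1/n),\qquad \sin\kappa_e\ell_e=-\operatorname{sgn}b_e+O(1/n).
\end{equation}
For $u\in\ell^2(Y)$, let $K(z)u$ be the function with vertex values $u$ that solves $-f''=\kappa_e^2f$ on each edge. Integration by parts gives
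$$Q(f,K(z)u)-z\la f,K(z)u\ra=\la f|_Y,D(z)u\ra$$
for every $f$ in the form domain, where
$$D(z)_{yy'}=-\frac{c_e\kappa_e}{\sin\kappa_e\ell_e}\quad(e=[y,y']),\qquad D(z)_{yy}=B_{yy}-zm_y+\sum_{e\ni y}c_e\kappa_e\cot\kappa_e\ell_e .$$
By \eqref{eq-trig}, entry by entry and with fixed finite range,
\begin{equation}\label{eq-D}
D(z)=B-z1_X+O(1/n).
\end{equation}
By Proposition \ref{prop-net}, $B-z1_X$ is invertible whenever $A-z$ is, and the block of its inverse on $X$ is $(A-z)^{-1}$.

Let $H_D$ be the direct sum of the Dirichlet operators $-\partial_s^2-p_e^2$. Splitting a function into $K(z)u$ and a part that vanishes on $Y$, we get
\begin{equation}\label{eq-krein}
(H_\Sigma-z)^{-1}=(H_D-z)^{-1}+K(z)D(z)^{-1}K(\bar z)^* .
\end{equation}
The spectrum of $H_D$ is at distance of order $n$ from $0$, so the first term is $O(1/n)$. The edges and the vertices outside $X$ have mass $O(1/n)$, so
$$\|K(z)u-\Pi^*(u|_X)\|\le Cn^{-1/2}\|u\|.$$
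This proves part 1.

By \eqref{eq-krein}, $\Pi(H_\Sigma-z)^{-1}\Pi^*$ is exactly the block of $D(z)^{-1}$ on $X$. In the periodic case \eqref{eq-D} holds with all derivatives in $k$, which gives the convergence in part 2. For $z=\pm L$ the splitting above is orthogonal for the form $Q-z$. So the number of eigenvalues of $H_\Sigma(k)$ below $z$ is $N_0$ plus the number of negative eigenvalues of $D(z)$ on $\ell_k(Y)$. By \eqref{eq-D} and property 3 of Proposition \ref{prop-net}, the latter is the number of eigenvalues of $A(k)$ below $z$.
\qed

\subsection{From wires to potentials}\label{sec-gauss}

Fix $n$. Let $\gamma_\eta$ be the centred Gaussian density on $\R^d$ with covariance $\eta^2\,\mathrm{Id}$, where $0<\eta\le1$. Define
\begin{equation}\label{eq-V}
w=\gamma_\eta*\nu,\qquad U_\eta=\frac{\gamma_\eta*(U\nu)}{w},\qquad V=U_\eta+\frac{\Delta\sqrt w}{\sqrt w}.
\end{equation}
The weight $w$ is smooth, positive, $G$-invariant and independent of $A$. Also $|U_\eta|\le\|U\|_\infty$. Let $H_\eta$ be the operator on $L^2(w\,dx)$ with form
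$$Q_\eta(v_1,v_2)=I_\eta(v_1,v_2)+\int U_\eta\overline{v_1}v_2\,w\,dx,\qquad I_\eta(v_1,v_2)=\int\nabla\overline{v_1}\cdot\nabla v_2\,w\,dx .$$
An integration by parts shows that $v\mapsto\sqrt w\,v$ is a unitary equivalence between $H_\eta$ and $H_V$. We compare $H_\eta$ with $H_\Sigma$ through the equivariant map
$$S:L^2(w\,dx)\to L^2(\nu),\qquad Sv=(\gamma_\eta*v)|_\Sigma .$$

\begin{proposition}\label{prop-gauss}
Let $\chi$ be a continuous function on $\R$ that vanishes at infinity. As $\eta\to0$, the operators
$$\chi(H_\eta)-S^*\chi(H_\Sigma)S,\qquad S\chi(H_\eta)S^*-\chi(H_\Sigma),\qquad(1-SS^*)\chi(H_\Sigma)$$
tend to zero in norm, uniformly in $A\in\mca$.
\end{proposition}

\Proof
Write $\|v\|_1^2=I_\eta(v,v)+\|v\|^2$ and $\|f\|_1^2=I(f,f)+\|f\|^2$. Constants may depend on $n$, but not on $\eta$ or $A$.

\emph{Step 1: two Gaussian inequalities.} For a bounded function $\theta$ on $\Sigma$ we have $\int F\,\gamma_\eta*(\theta\nu)\,dx=\int(\gamma_\eta*F)\,\theta\,d\nu$. Jensen's inequality, applied to $v$ and to $\nabla v$, therefore gives
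\begin{equation}\label{eq-jensen}
\|Sv\|\le\|v\|,\qquad\|Sv\|_1\le\|v\|_1 .
\end{equation}
The Gaussian Poincar\'e inequality states that
$$\gamma_\eta*|v|^2-|\gamma_\eta*v|^2\le\eta^2\,\gamma_\eta*|\nabla v|^2 .$$
Bounding a covariance by the product of two standard deviations, we obtain
\begin{equation}\label{eq-cov}
\Big|\int\overline{v_1}v_2\,\gamma_\eta*(\theta\nu)\,dx-\int\overline{Sv_1}\,Sv_2\,\theta\,d\nu\Big|\le\eta\,\|\theta\|_\infty\|v_1\|\,\|v_2\|_1 .
\end{equation}

\emph{Step 2: adapted functions.} Call a smooth function $\varphi$ on $\R^d$ \emph{adapted} if $\nabla\varphi$ vanishes on $Y$ and is tangent to every edge. Put $[\varphi]^2=\sum_{l\in\Lambda}\|\varphi\|^2_{C^2(\Omega+l)}$. Then $\|\varphi\|_1\le C[\varphi]$. The mean value theorem and the decay of the Gaussian give
$$\iint\big(|\varphi(x)-\varphi(y)|^2+|\nabla\varphi(x)-\nabla\varphi(y)|^2\big)\gamma_\eta(x-y)\,dx\,d\nu(y)\le C\eta^2[\varphi]^2 .$$
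Now $I_\eta(v,\varphi)=\iint\nabla\overline{v}(x)\cdot\nabla\varphi(x)\,\gamma_\eta(x-y)\,dx\,d\nu(y)$. If we replace $\nabla\varphi(x)$ by $\nabla\varphi(y)$, this becomes $\int\nabla(\gamma_\eta*\overline v)\cdot\nabla\varphi\,d\nu$, which is $I(Sv,\varphi|_\Sigma)$ for adapted $\varphi$. Hence, for adapted $\varphi$,
\begin{equation}\label{eq-adapt}
\|S\varphi-\varphi|_\Sigma\|_1\le C\eta[\varphi],\qquad|I_\eta(v,\varphi)-I(Sv,\varphi|_\Sigma)|\le C\eta\|v\|_1[\varphi].
\end{equation}

Fix $C_0\ge\|U\|_\infty+1$, and put $T=(H_\Sigma+C_0)^{-1}$ and $T_\eta=(H_\eta+C_0)^{-1}$. Let $f=T\xi$ with $\|\xi\|=1$. The equation on the edges gives $\sum_e\|f\|^2_{H^2(e)}\le C$. We claim that for each $\delta>0$ there is an adapted $\varphi$ with
\begin{equation}\label{eq-approx}
\|\varphi|_\Sigma-f\|_1\le\delta,\qquad[\varphi]\le C_\delta ,
\end{equation}
where $C_\delta$ does not depend on $\xi$.

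On each edge, reparametrize $f$ so that it is constant near both ends, and then mollify. These linear operations preserve the end values, are bounded from $H^1(e)$ to $C^2(e)$, and tend strongly to the identity on $H^1(e)$. By compactness they converge in norm from $H^2(e)$ to $H^1(e)$, and there are only finitely many shapes of edges. Extend the resulting function to be constant on small balls around the vertices, and constant in the normal directions on much thinner tubes around the edges. The extensions agree on overlaps, because edges meet only at their ends. A periodic cutoff equal to $1$ near $\Sigma$ then gives \eqref{eq-approx}.

\emph{Step 3: the resolvents.} Put $\delta'=\delta+C_\delta\eta$. By \eqref{eq-cov}--\eqref{eq-approx},
$$|\la v,\varphi\ra-\la Sv,f\ra|\le C\delta'\|v\|,\qquad\text{that is,}\qquad\|\varphi-S^*f\|\le C\delta' .$$
Applying $S$ gives $\|f-SS^*f\|\le C\delta'$. The same estimates and \eqref{eq-jensen} give
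$$(Q_\eta+C_0)(v,\varphi)=(Q+C_0)(Sv,f)+O(\delta')\|v\|_1=\la v,S^*\xi\ra+O(\delta')\|v\|_1 .$$
Taking $v=\varphi-T_\eta S^*\xi$, we find $\|\varphi-T_\eta S^*\xi\|\le C\delta'$. Finally, \eqref{eq-cov} with $\theta=1$ gives $\|(1-S^*S)T_\eta\|\le\eta$. Letting $\eta\to0$ and then $\delta\to0$, we conclude that
$$T_\eta S^*-S^*T,\qquad(1-S^*S)T_\eta,\qquad(1-SS^*)T$$
tend to zero in norm. This proves the proposition when $\chi(\lambda)$ is a polynomial in $(\lambda+C_0)^{-1}$ without constant term. The general case follows from the Weierstrass theorem.
\qed

\subsection{Proof of the main theorem}\label{sec-proof}

\emph{Step 1: a family of targets.} By Lemma \ref{lem-embed}, regard $\mce$ as a subbundle of $\ell(X)$, of rank $m$. The $r$-jets on $Z$ of smooth equivariant self-adjoint endomorphisms of $\mce$ form a finite-dimensional real vector space. Choose such endomorphisms $A^1,\dots,A^s$ whose jets are a basis, and so identify this space with $\R^s$. Put
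$$A_t=A+\sum_jt_jA^j,\qquad|t|\le\delta .$$
Fix $\delta>0$ so small that $\|A_t(k)\|<L$ and $\|A_t-A\|_{C^r}<\epsilon/2$. Let $\tilde A_t$ be the extension of $A_t$ to $\ell(X)$ by the scalar $L+1$ on $\mce^\perp$.

Let $\epsilon'>0$. We will construct a continuous family $V_t$ of invariant trigonometric polynomials, and smooth equivariant maps $J(k):\ell_k(X)\to L^2_k$, with three properties. The operator $H_{V_t}(k)$ has $m$ eigenvalues in $(-L,L)$ and none at $\pm L$; conclusion 3 holds; and
\begin{equation}\label{eq-goal}
\big\|J^*(H_{V_t}-z)^{-1}J-(\tilde A_t-z)^{-1}\big\|_{C^r}<\epsilon'\qquad(|z|=L,\ |t|\le\delta).
\end{equation}
First truncate $\tilde A_t$ at a large range $R$. This gives a compact family in $\mca$, for some $M$, to which part 2 of Proposition \ref{prop-wire} applies. Choose $R$, and then $n$, so that each of the two resolvent errors is less than $\epsilon'/4$ in $C^r$. Define $V_t$ by \eqref{eq-V}, and put $J=\sqrt w\,S^*\Pi^*$. It remains to choose $\eta$.

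\emph{Step 2: the bands in the window.} Apply Proposition \ref{prop-gauss} with $\chi$ supported near $\pm L$. It shows that for small $\eta$ the spectrum of $H_\eta$ stays at a fixed distance from $\pm L$. Both $H_\eta$ and $H_\Sigma$ are bounded below by $-\|U\|_\infty$. So their spectral projections $P_\eta$ and $P_\Sigma$ for $(-L,L)$, or for $(-\infty,-L)$, are given by a fixed continuous $\chi$ of compact support. Hence in every fibre
$$\|P_\eta-S^*P_\Sigma S\|<1,\qquad\|P_\Sigma-SP_\eta S^*\|<1,$$
and the ranks agree. Thus $H_{V_t}(k)$ has $N_0$ eigenvalues below $-L$ and $m$ in $(-L,L)$. In the same way,
\begin{equation}\label{eq-F}
J^*(H_{V_t}(k)-z)^{-1}J=\Pi S(H_\eta(k)-z)^{-1}S^*\Pi^*\longrightarrow\Pi(H_\Sigma(k)-z)^{-1}\Pi^*
\end{equation}
uniformly in $k$, $t$ and $|z|=L$.

To control derivatives, identify $L^2_k$ with $L^2_0$. The form of $H_\eta(k)$ is then a polynomial in $k$. Moving a real $k$ by a complex $\kappa$ with $|\kappa|\le1$ changes it by at most $C|\kappa|$ relative to $Q_\eta+C_0$, where $C$ is independent of $\eta$. By a Neumann series, the resolvent is holomorphic and uniformly bounded on a strip $|\operatorname{Im}k|<c$ independent of $\eta$, $t$ and $z$. The operator $S(k)$ has kernel $\gamma_\eta(x-y)e^{ik\cdot(x-y)}$. It is entire in $k$, with norm at most $e^{\eta^2|\operatorname{Im}k|^2}$ by the Cauchy--Schwarz inequality, and its adjoint extends as $S(\bar k)^*$. So the left side of \eqref{eq-F} is uniformly bounded in $C^{r+1}$. By interpolation, \eqref{eq-F} holds in $C^r$. This gives \eqref{eq-goal} for small $\eta$.

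\emph{Step 3: the lower bands.} For large $n$, the first $N_e$ Dirichlet eigenvalues on $e$ lie below $-L$. Approximate their eigenfunctions in $H^1$ by real smooth functions, compactly supported inside $e$ and even or odd about its midpoint. Make the same choice along each orbit of edges. The form $Q+L$ is negative definite on their span. Extend them to $\R^d$ by a radial cutoff in the normal variables, equal to $1$ near $e$. Take it so narrow that the supports avoid the rest of $\Sigma$ and are disjoint for different edges.

The extended functions are adapted, and $G$ permutes them up to sign. By \eqref{eq-cov} and \eqref{eq-adapt}, $Q_\eta+L$ is negative definite on their span for small $\eta$. Multiply them by $\sqrt w$. Their Bloch sums then span an $N_0$-dimensional subspace of $L^2_k$ on which $H_{V_t}+L$ is negative definite. The spectral projection below $-L$ is injective on this subspace, and has rank $N_0$. So it maps the Bloch sums to a frame of the lower bands, analytic in $k$. Orthonormalize this frame by the inverse square root of its Gram matrix. This preserves analyticity and the action of $\hat G$, and gives conclusion 3.

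\emph{Step 4: trigonometric polynomials.} Now $\eta$ is fixed. The Fourier sums of $V_t$ over large balls are real and $G$-invariant, and converge to $V_t$ uniformly in $x$ and $t$. The eigenvalue counts, the bound \eqref{eq-goal} and the negativity in Step 3 all survive a small bounded perturbation of the potential. So we may replace $V_t$ by such a sum, keeping $J$.

\emph{Step 5: exact jets.} Let $P_t(k)$ be the spectral projection of $H_{V_t}(k)$ for $(-L,L)$, and put $\Theta_t=P_tJ|_\mce$. Integrate \eqref{eq-goal} over $|z|=L$ against $1$ and against $z$. This gives, in $C^r$,
$$\Theta_t^*\Theta_t=1+O(\epsilon'),\qquad\Theta_t^*H_{V_t}\Theta_t=A_t+O(\epsilon').$$
Hence $\Phi_t=\Theta_t(\Theta_t^*\Theta_t)^{-1/2}$ is an equivariant isometry. It is onto the range of $P_t$, since both spaces have dimension $m$. The Hamiltonian $h_t=\Phi_t^*H_{V_t}\Phi_t$ is continuous in $t$ with values in $C^r$, and $\|h_t-A_t\|_{C^r}=O(\epsilon')$.

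The jet of $h_t-A$ on $Z$ therefore equals $t+e(t)$, where $e$ is continuous and $|e(t)|=O(\epsilon')$. Choose $\epsilon'$ so small that $|e(t)|\le\delta$ and $\|h_t-A_t\|_{C^r}<\epsilon/2$. By Brouwer's theorem, $t\mapsto-e(t)$ has a fixed point in the ball $|t|\le\delta$. At this point the jet vanishes, and $V=V_t$ has all the stated properties.
\qed

\section{Interfaces and symmetry breaking perturbations}\label{sec-interface}

Periodicity of $A$ was used only in part 2 of Proposition \ref{prop-wire} and in Section \ref{sec-proof}. The construction therefore also reproduces lattice models with domain walls, corners or disorder.

\begin{theorem}\label{thm-interface}
Let $X$ be a free set and let $R,M,\epsilon>0$. There is an equivariant isometry $J:\ell^2(X)\to L^2(\R^d)$, and for each $A\in\mca$ a bounded smooth real potential $V_A$, such that $V_{gA}=gV_A$ for $g\in G$ and
\begin{equation}\label{eq-nr}
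\big\|(H_{V_A}-i)^{-1}-J(A-i)^{-1}J^*\big\|<\epsilon .
\end{equation}
\end{theorem}

\Proof
Define $V_A$ by \eqref{eq-V} and put $J_0=\sqrt w\,S^*\Pi^*$. Take $n$ large and then $\eta$ small. Propositions \ref{prop-wire} and \ref{prop-gauss}, with $\chi(\lambda)=(\lambda-i)^{-1}$, give \eqref{eq-nr} for $J_0$ with an arbitrarily small error. They also show that $(1-SS^*)\Pi^*(A-i)^{-1}$ is small. Taking $A=0$, we see that $J_0^*J_0=\Pi SS^*\Pi^*$ is close to the identity. Set $J=J_0(J_0^*J_0)^{-1/2}$.
\qed

\begin{remark}
Let $A$ be the honeycomb hopping matrix with shrunk hexagons on one side of a lattice line and expanded hexagons on the other, the lattice version of the interface proposed in \cite{WH,CZ1}. By \eqref{eq-V} and property 2 of Proposition \ref{prop-net}, $V_A$ is periodic along the line and tends to a periodic potential on each side. The bound \eqref{eq-nr} holds for each momentum along the line. So, for small $\epsilon$, $H_{V_A}$ has the same edge dispersion curves as $A$, up to a small error and with the same multiplicities, in any closed interval inside the common bulk gap.
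\end{remark}

\section{Degeneracies and examples}\label{sec-examples}

We now apply Theorem \ref{thm-main}. Every potential produced in this section is a real trigonometric polynomial.

\subsection{Classification of degeneracies}

Let $\hat G_0$ be the stabilizer of $k_0\in\Omega^*$ in $\hat G$. An $m$-dimensional eigenspace of $H_V(k_0)$ carries an action $\rho$ of $\hat G_0$ by unitary and antiunitary maps, with $\rho(l)=e^{-ik_0\cdot l}$ for $l\in\Lambda$. Multiplication by $e^{i\kappa\cdot x}$ maps $L^2_{k_0}$ to $L^2_{k_0+\kappa}$, and commutes with $\hat G_0$ up to scalar phases. Projecting onto the $m$ bands and orthonormalizing gives an effective Hamiltonian $h(\kappa)$ with
\begin{equation}\label{eq-equiv}
\rho(g)h(\kappa)\rho(g)^{-1}=h(g\kappa),\qquad g\in\hat G_0 .
\end{equation}
There is no other restriction, to any finite order.

\begin{corollary}\label{cor-local}
Let $\rho$ be any such action on $\C^m$. Let $h$ be a Hermitian matrix polynomial of degree at most $r$ that satisfies \eqref{eq-equiv} and $h(0)=0$. Then there is a $G$-invariant $V$ for which $0$ is an eigenvalue of $H_V(k_0)$ of multiplicity $m$ and symmetry type $\rho$. In a suitable frame, the effective Hamiltonian of these $m$ bands is $h(\kappa)+O(|\kappa|^{r+1})$.
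\end{corollary}

\Proof
Let $X$ consist of $m$ free orbits $Gx_j$. Choose a basis $e_j$ of $\C^m$, fixed by $\rho(\mcc)$ if $\mcc\in\hat G_0$. Let $T_0e_j\in\ell_{k_0}(X)$ be supported on $x_j+\Lambda$, with value $1$ at $x_j$. The linear map
$$T=\sum_{g\in\hat G_0/\Lambda}g\,T_0\,\rho(g)^{-1}$$
commutes with $\hat G_0$. It is injective, because $(Te)(x_j)$ is once or twice the $j$th coordinate of $e$. After normalizing $T$, we may regard $\C^m$ as a subspace of $\ell_{k_0}(X)$.

Identify $\ell_{k_0+\kappa}(X)$ with $\ell_{k_0}(X)$ through $e^{i\kappa\cdot x}$. By \eqref{eq-equiv}, $h(\kappa)\oplus1$ commutes with $\hat G_0$ near $k_0$. Multiply it by a narrow radial cutoff equal to $1$ near $\kappa=0$, transport it to the orbit of $k_0$, and extend it by zero. This is a band model on $\ell(X)$. Theorem \ref{thm-main} with $Z=\{k_0\}$ gives a Hamiltonian $(h(\kappa)\oplus1)+O(|\kappa|^{r+1})$. Block diagonalizing it changes only the remainder.
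\qed

\subsection{Dirac cones of every multiplicity}

Let $v_1,v_2\in\R^2$ have equal length and meet at an angle of $\pi/3$. Put $u_1=v_1+v_2$ and $u_2=2v_2-v_1$. The symmetries of a super honeycomb potential \cite{CZ1} form the group $G$ generated by the translations $v_1,v_2$ and the rotation by $\pi/3$. Its bands are taken with respect to the coarser lattice $\Z u_1\oplus\Z u_2$.

\begin{corollary}\label{cor-cones}
Let $n\ge1$ and $s_1,\dots,s_n>0$. There is a potential with the super honeycomb symmetries for which $0$ is an eigenvalue of multiplicity $4n$ at the $\Gamma$ point $k=0$, and is not an eigenvalue at any other momentum. The $4n$ bands through this point are
$$\pm s_j|k|+O(|k|^2),\qquad j=1,\dots,n,$$
each taken twice.

Conversely, let $V$ be any bounded real periodic potential on $\R^2$. If all the bands through an eigenvalue $\mu_D$ at $k=0$ satisfy $|\mu(k)-\mu_D|\ge c|k|$ for small $k$, with $c>0$, then the multiplicity of $\mu_D$ is divisible by four.
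\end{corollary}

\Proof
Let $A_0$ be the adjacency matrix of the hexagonal tiling centred at $\Z v_1\oplus\Z v_2$. Its bands are $\pm|1+e^{ik\cdot v_1}+e^{ik\cdot v_2}|$. They vanish only at $\pm K$, where $K\cdot v_1=-K\cdot v_2=2\pi/3$, and there they form round cones of some slope $s_0$. Apply Theorem \ref{thm-main} to $A=\bigoplus_j(s_j/s_0)A_0$, with $Z=\{\pm K\}$ and $r=2$. Then
$$\|h(k)-A(k)\|\le C\epsilon\operatorname{dist}(k,Z)^2,\qquad\|A(k)^{-1}\|\le C\operatorname{dist}(k,Z)^{-1}.$$
For small $\epsilon$, therefore, $h$ has the same cones as $A$ and is invertible off $Z$. Since $K\cdot u_1$ and $K\cdot u_2$ lie in $2\pi\Z$, both points $\pm K$ fold to $\Gamma$ for the coarser lattice.

For the converse, take a real orthonormal basis $\phi_1,\dots,\phi_m$ of the eigenspace. To first order, $\mu(k)-\mu_D$ runs over the eigenvalues of $-2iN(k)$, where $N(k)_{ab}=\la\phi_a,k\cdot\nabla\phi_b\ra$ is real and antisymmetric. By hypothesis $N(k)$ is invertible for $k\ne0$. So $m$ is even, and the Pfaffian of $N(k)$ has no zero on the unit circle. The Pfaffian is homogeneous of degree $m/2$, so $m/2$ is even.
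\qed

\subsection{Further examples}

Below, $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. On a trivial bundle, $\mcc$ acts by complex conjugation.

\paragraph{A Weyl semimetal without magnetic field.} Take $G=\Z^3$ and
$$A(k)=\cos k_1\,\sigma_1+\sin k_3\,\sigma_2+(\cos k_2+\cos k_3-1)\,\sigma_3 .$$
This matrix is singular only at the four points $(\pm\pi/2,\pm\pi/2,0)$, and near them its eigenvalues are $\pm|\kappa|+O(|\kappa|^2)$. The argument of Corollary \ref{cor-cones} gives an operator $-\Delta+V$ on $\R^3$ whose Fermi surface at energy $0$ consists of exactly these four Weyl points.

\paragraph{Knotted nodal lines.} Let $G$ be generated by $\Z^3$ and $x\mapsto-x$, with the latter acting as the identity on $\C^2$. A band model is then an even function of $k$ with real symmetric values. Let $\mathcal L$ be any link in a small ball disjoint from its negative. A Seifert surface provides a smooth even function $f:\Omega^*\to\C$ that vanishes exactly on $\mathcal L\cup-\mathcal L$, and does so transversally. Take $A=\operatorname{Re}f\,\sigma_1+\operatorname{Im}f\,\sigma_3$. The resulting $h$ is real symmetric and $C^1$-close to $A$. So two bands of $H_V$ touch exactly along a link isotopic to $\mathcal L\cup-\mathcal L$.

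\paragraph{Single bands.} For $G=\Z^d$, every smooth even function on $\Omega^*$ is a $C^r$ limit of isolated bands. In particular, every regular level set of such a function is isotopic to a Fermi surface. The choice $A(k)=\big(\sum_j(1-\cos k_j)\big)^q$, with $Z=\{0\}$ and $r=2q$, gives a gap edge at which the band is comparable to $|k|^{2q}$. So genericity cannot be removed from \cite{TY}, and the order of degeneracy is unbounded.

\paragraph{Topological bands.} Taking $A=0$ shows that every equivariant bundle is carried by an isolated group of bands of arbitrarily small width. For example, let $d=2$ and let $G$ be generated by $\Z^2$ and $x\mapsto-x$. Pull back the tangent bundle of the sphere by an even map $\Omega^*\to S^2$ of nonzero degree, and complexify. This gives two bands with nonzero Euler number, the fragile phase of \cite{APY}.

Finally, let $G=\Z^4$ and let $\mce_0$ be a line bundle with $\int c_1^2\ne0$. Put $\mce_k=(\mce_0)_k\oplus\overline{(\mce_0)_{-k}}$, with $\mcc$ exchanging the summands. Then $\int\mathrm{ch}_2(\mce)=\int c_1^2\ne0$. By conclusion 3 of Theorem \ref{thm-main}, the bundle of all bands below $L$ is nontrivial as well. Hence this Fermi projection has no exponentially localized Wannier basis. The triviality of time reversal symmetric Bloch bundles in dimensions $d\le3$ \cite{Pa} thus fails in dimension four, already for $-\Delta+V$.

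\end{document}
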